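\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}
\usepackage{tcolorbox}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\T{\mathbb T}
\def\p{\partial}
\def\cO{\mathcal O}
\def\cG{\mathcal G}
\def\eps{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[A sharp threshold for nonautonomous heat flows]{The sharp regularity threshold in the inverse problem for isotropic nonautonomous heat flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
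We consider the recovery of the time-dependent heat capacity and thermal conductivity of an isotropic body, in any dimension $n\geq2$, from temperature and heat flux measurements on its boundary. Suppose that in space the conductivity is $C^2$ and the heat capacity is $C^\alpha$, $0\leq\alpha<1$, where $\alpha=0$ means bounded and measurable, and that both are of Gevrey order $s$ in time. We prove uniqueness whenever $s<(3+\alpha)/2$, with no assumption on the geometry of the medium. For every $s>(3+\alpha)/2$ we construct two different media, with smooth conductivities, that give identical measurements. Thus uniqueness fails for H\"older coefficients of any exponent below one, even in the plane. The same number is the threshold for unique continuation from the boundary.
\end{abstract}

\maketitle

\section{Introduction}

Fix a final time $T>0$ and a bounded domain $\Omega\subset\R^n$, $n\geq2$, whose boundary is smooth. Put $M=[0,T]\times\overline\Omega$ and $\Sigma=(0,T)\times\p\Omega$. An isotropic body occupying $\Omega$ is described by two positive functions on $M$, its volumetric heat capacity $\rho$ and its thermal conductivity $\sigma$. If the body starts at temperature zero and is heated only through its surface, its temperature $u$ obeys
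\begin{equation}\label{heat}
\begin{cases}
\rho(t,x)\,\p_tu-\nabla\cdot(\sigma(t,x)\nabla u)=0&\text{in }(0,T)\times\Omega,\\
u=f&\text{on }\Sigma,\\
u|_{t=0}=0&\text{in }\Omega.
\end{cases}
\end{equation}
We work in the space
$$H^{1,2}(M)=H^1(0,T;L^2(\Omega))\cap L^2(0,T;H^2(\Omega)),$$
and write $\mathcal H(\Sigma)$ for the traces on $\Sigma$ of those of its elements that vanish at $t=0$. For the coefficients considered below, each $f\in\mathcal H(\Sigma)$ produces exactly one solution $u\in H^{1,2}(M)$. With $\nu$ the outer unit normal, the measurements are encoded in the Dirichlet-to-Neumann map
$$\Lambda_{\rho,\sigma}(f)=\sigma\,\p_\nu u|_\Sigma .$$
Our subject is the following question, posed by Feizmohammadi in \cite{Fe}.
\begin{tcolorbox}[colback=white]
\begin{itemize}
\item[(IP)] \emph{Does $\Lambda_{\rho,\sigma}$ determine the pair $(\rho,\sigma)$?}
\end{itemize}
\end{tcolorbox}
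\noindent This is the Calder\'on problem for a medium that changes while it is being measured. It also arises when a quasilinear heat equation is linearized around a nonstationary state. In contrast with anisotropic problems, (IP) has no invariance under changes of coordinates, so one expects the coefficients themselves to be determined.

\subsection{Previous literature}
For the Calder\'on problem, uniqueness of a smooth isotropic conductivity in dimension $n\geq3$ is due to Sylvester and Uhlmann \cite{SU}. In the plane, Astala and P\"aiv\"arinta \cite{AP} proved it for all bounded measurable conductivities, and Bukhgeim \cite{Bu} treated general potentials. A solution of the smooth anisotropic problem is announced in the recent preprint \cite{OAI}.

When $\rho$ and $\sigma$ do not depend on time, (IP) reduces to a spectral problem and has a positive answer; see \cite{CK,KKLM}. Time-dependent lower order terms have been recovered under the assumption that the principal part is known; see \cite{Is,ChK,CaK} and, on manifolds, \cite{LP}. The closest earlier result is the theorem of \cite{Fe}. It gives uniqueness in (IP) for smooth coefficients, provided that the metric $(\rho/\sigma)(t,\cdot)\,dx^2$ on $\overline\Omega$ is simple at every time. This excludes conjugate points, trapped geodesics and nonconvex boundaries. The proof passes through boundary rigidity, for which some restriction of this kind is necessary. Results on time-dependent principal coefficients in the wave equation likewise rest on analyticity in time \cite{Es} or on geometric conditions \cite{ORS}.

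On the negative side, Daud\'e, Kamran and Nicoleau \cite{DKN} used the failure of unique continuation to obtain counterexamples with H\"older coefficients for the anisotropic Calder\'on problem with partial data in dimension $n\geq3$. For some anisotropic problems with a fixed potential or frequency, analyticity is the dividing line between uniqueness and nonuniqueness \cite{DEHKN}. We are not aware of an earlier counterexample to (IP) with continuous coefficients.

\subsection{Main results}
For $s>1$ and a Banach space $E$, let $G^s(E)$ be the Gevrey class of smooth maps $f:[0,T]\to E$ such that, for some $C$,
$$\|\p_t^kf(t)\|_E\leq C^{k+1}(k!)^s\qquad\text{for all }t\in[0,T],\ k\geq0.$$
We write $X^\alpha=C^\alpha(\overline\Omega)$ for $0<\alpha<1$, and $X^0=L^\infty(\Omega)$.

\begin{hypothesis}\label{hypo}
The functions $\rho$ and $\sigma$ are bounded below by a positive constant, and
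$$\rho\in G^s(X^\alpha),\qquad\sigma\in G^s(C^2(\overline\Omega)).$$
\end{hypothesis}

No condition is placed on the size of the coefficients or on the shape of $\Omega$. Since $s>1$, the hypothesis allows changes of the medium that are confined to a time interval. For $\alpha=0$ it also allows arbitrary jumps of $\rho$ in space.

\begin{theorem}\label{thm_uniq}
Let $n\geq2$, $0\leq\alpha<1$ and $1<s<\frac{3+\alpha}2$. Suppose that $(\rho_1,\sigma_1)$ and $(\rho_2,\sigma_2)$ satisfy Hypothesis~\ref{hypo}. If $\Lambda_{\rho_1,\sigma_1}=\Lambda_{\rho_2,\sigma_2}$, then $\rho_1=\rho_2$ and $\sigma_1=\sigma_2$.
\end{theorem}

The exponent cannot be improved, for any $\alpha$ and in any dimension.

\begin{theorem}\label{thm_counter}
Let $n\geq2$, $0\leq\alpha<1$ and $s>\frac{3+\alpha}2$, and let $\mathcal B\Subset\Omega$ be a ball. There are pairs $(\rho_1,\sigma_1)$ and $(\rho_2,\sigma_2)$ satisfying Hypothesis~\ref{hypo} such that
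$$\Lambda_{\rho_1,\sigma_1}=\Lambda_{\rho_2,\sigma_2},\qquad\rho_1\neq\rho_2,\qquad\sigma_1\neq\sigma_2 .$$
The two pairs coincide outside $[0,T]\times\mathcal B$. Both conductivities belong to $C^\infty(M)$, and $\sigma_1$ is independent of time.
\end{theorem}

In particular, for every $\alpha<1$ the answer to (IP) is negative among coefficients that are $C^\alpha$ in space and $C^\infty$ in time. This includes $n=2$, where a static conductivity is determined by stationary measurements even if it is merely bounded \cite{AP}.

\subsection{Result on unique continuation and future work}
Parabolic equations whose leading coefficients are Lipschitz have the unique continuation property in space; see for instance \cite{KT}. Below Lipschitz regularity we obtain the following dichotomy. No initial condition is imposed in it.

\begin{theorem}\label{thm_uc}
Let $n\geq2$ and $0\leq\alpha<1$.
\begin{itemize}
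\item[(i)] Let Hypothesis~\ref{hypo} hold with $s<\frac{3+\alpha}2$. If $u\in H^{1,2}(M)$ solves $\rho\,\p_tu=\nabla\cdot(\sigma\nabla u)$ and $u=\p_\nu u=0$ on $\Sigma$, then $u=0$.
\item[(ii)] If $s>\frac{3+\alpha}2$, there is a pair satisfying Hypothesis~\ref{hypo} for which this equation has a nonzero smooth solution vanishing near $\Sigma$.
\end{itemize}
\end{theorem}

Some questions are not decided here. One is the endpoint $s=\frac{3+\alpha}2$. Another is the case in which $\rho$ is Lipschitz or smooth in space and $s\geq2$; in particular, Theorem~\ref{thm_uniq} does not contain the theorem of \cite{Fe}. Finally, the media in Theorem~\ref{thm_counter} have the same ratio $\rho/\sigma$, and we do not know whether this ratio is determined above the threshold.

\subsection{Outline of key ideas}
As in \cite{SU,Fe}, a change of variables leads to the operator $\gamma\,\p_t-\Delta+q$ with $\gamma=\rho/\sigma$. The solutions used in \cite{Fe} follow the geodesics of $\gamma\,dx^2$. We use instead the harmonic exponentials of \cite{SU} and \cite{Bu}, and regard all of $\gamma\,\p_t$ as a perturbation. The difficulty is that this perturbation is unbounded: at time frequency $\omega$ it acts as the potential $i\omega\gamma$.

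In Section~\ref{sec_energy} we show that a convex Carleman weight of size about $B$ controls this potential when $|\omega|\ll B^{(3+\alpha)/2}$. Frequency $\omega$ therefore costs a factor of roughly $\exp(|\omega|^{2/(3+\alpha)})$, while Gevrey regularity supplies $\exp(-c|\omega|^{1/s})$. We combine the frequencies by giving each block of them its own weight. Mollifying a H\"older coefficient at a scale tied to the large parameter goes back to \cite{CDS}, and the exponent $3+\alpha$ occurs in the resolvent estimates of \cite{Vo}. The use of regularity in time in Carleman estimates is due to Tataru \cite{Ta}; see \cite{FLL} for a Gevrey version for Schr\"odinger operators.

For Theorem~\ref{thm_counter} we construct a solution with compact support in space and use it to rescale the coefficients, as in \cite{DKN}. The solution is handed from one mode to a faster decaying one infinitely often, in the manner of Pli\'s \cite{Pl} and Miller \cite{Mi}. To reach the exponent $\frac{3+\alpha}2$, almost all of these transitions must take place at a fixed time frequency, as in Meshkov's example \cite{Me}. There are two new obstacles. First, Meshkov uses a general complex potential, whereas $i\omega\gamma$ is purely imaginary and, to first order, does not change the rate of decay across a flat layer. We get around this by switching modes along a strongly oscillating curve. Second, when the time frequency changes, the errors must be absorbed in a real coefficient multiplying $\p_tu$, although $\p_tu$ has zeros. This is done by an explicit formula in Lemma~\ref{lem_time}.

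\section{Determination of $\sigma$ and $\p_\nu\sigma$ on $\Sigma$}

The goal of this section is the following boundary result, which holds for all $\alpha$ and $s$.

\begin{proposition}\label{prop_boundary}
If two pairs satisfy Hypothesis~\ref{hypo} and $\Lambda_{\rho_1,\sigma_1}=\Lambda_{\rho_2,\sigma_2}$, then $\sigma_1=\sigma_2$ and $\p_\nu\sigma_1=\p_\nu\sigma_2$ on $\Sigma$.
\end{proposition}

\subsection{A change of variables}
Set
\begin{equation}\label{change}
a=\sqrt\sigma,\qquad\gamma=\frac\rho\sigma,\qquad q=\frac{\Delta a-\gamma\,\p_ta}{a},\qquad L=\gamma\,\p_t-\Delta+q .
\end{equation}
Gevrey classes are stable under products and under composition with analytic functions. Hence $\gamma\in G^s(X^\alpha)$ and $q\in G^s(X^0)$. A direct computation gives
\begin{equation}\label{liouville}
\rho\,\p_tu-\nabla\cdot(\sigma\nabla u)=a\,L(au),\qquad La=0.
\end{equation}
For $F\in L^2(M)$, the equation $Lu=F$ has a unique solution $u\in H^{1,2}(M)$ vanishing on $\Sigma$ and at $t=0$, and
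\begin{equation}\label{forward}
\|u\|_{H^{1,2}(M)}\leq C\|F\|_{L^2(M)}.
\end{equation}
Indeed, the estimate follows by multiplying by $\p_t\bar u$ and using Gr\"onwall's lemma and elliptic regularity. Existence follows by the method of continuity from $\gamma=1$, $q=0$. In particular \eqref{heat} is well posed.

Define $\Gamma_{\gamma,q}(f)=\p_\nu u|_\Sigma$, where $Lu=0$, $u|_\Sigma=f$ and $u|_{t=0}=0$. By \eqref{liouville},
\begin{equation}\label{DN_rel}
\Lambda_{\rho,\sigma}(f)=a\,\Gamma_{\gamma,q}(af)-a(\p_\nu a)f .
\end{equation}

\subsection{Oscillating boundary data}
\begin{proof}[Proof of Proposition~\ref{prop_boundary}]
Let $\psi$ be a coordinate function on a patch of $\p\Omega$, let $\eta\in C_c^\infty(\Sigma)$ be real and supported over this patch, and put $f_N=\eta e^{iN\psi}$. For each $t$, let $F_N(t,\cdot)$ be the harmonic extension of $af_N$. Let $u_N$ solve $Lu_N=0$ with boundary values $af_N$ and zero initial value.

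Harmonic extension is compact from $L^2(\p\Omega)$ to $L^2(\Omega)$, so $F_N\to0$ in $H^1(0,T;L^2(\Omega))$. By \eqref{forward}, applied to $u_N-F_N$, the same is true of $u_N$. Green's formula and \eqref{DN_rel} now give
\begin{equation}\label{bdry}
\int_\Sigma\Lambda_{\rho,\sigma}(f_N)\,\bar f_N=\int_M|\nabla F_N|^2-\int_\Sigma a(\p_\nu a)\,\eta^2+o(1).
\end{equation}
The Dirichlet-to-Neumann map of the Laplacian is a pseudodifferential operator with principal symbol $|\xi|$. Hence
$$N^{-1}\int_M|\nabla F_N|^2\to\int_\Sigma|d\psi|\,a^2\eta^2$$
when $a$ is smooth. The limit extends to $a\in C^1$ by approximation, since the left side is a quadratic form in $a$ bounded by $C\|a\|_{C^1}^2$. Thus \eqref{bdry} determines $a|_\Sigma$. The first term on the right of \eqref{bdry} is then the same for both pairs, and the second term determines $\p_\nu a$.
\end{proof}

\section{Reformulation of the inverse problem}

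The positive results will follow from a statement about the operator $L$.

\begin{theorem}\label{thm_alt}
Let $1<s<\frac{3+\alpha}2$. For $j=1,2$, let $\gamma_j\in G^s(X^\alpha)$ be bounded below by a positive constant, let $q_j\in G^s(X^0)$, and put $L_j=\gamma_j\p_t-\Delta+q_j$.
\begin{itemize}
\item[(i)] If $v\in H^{1,2}(M)$, $L_1v=0$ and $v=\p_\nu v=0$ on $\Sigma$, then $v=0$.
\item[(ii)] If $\Gamma_{\gamma_1,q_1}=\Gamma_{\gamma_2,q_2}$, then $\gamma_1=\gamma_2$ and $q_1=q_2$.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm_uniq} and \ref{thm_uc}(i) via Theorem~\ref{thm_alt}]
Theorem~\ref{thm_uc}(i) follows from (i) and \eqref{liouville}. In the setting of Theorem~\ref{thm_uniq}, define $a_j,\gamma_j,q_j$ by \eqref{change}. Proposition~\ref{prop_boundary} and \eqref{DN_rel} give $\Gamma_{\gamma_1,q_1}=\Gamma_{\gamma_2,q_2}$, so $L_1=L_2$ by (ii). Then $a_1-a_2$ solves $L_1v=0$ and has zero Cauchy data on $\Sigma$. By (i), $a_1=a_2$. Hence $\sigma_1=\sigma_2$ and $\rho_1=\rho_2$.
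\end{proof}

We prove (i) in Section~\ref{sec_energy} and (ii) in Sections~\ref{sec_exp} and \ref{sec_det}.

\section{Energy estimates with weights depending on the time frequency}\label{sec_energy}

Until the end of Section~\ref{sec_det} we fix exponents
$$1<s<\kappa<\kappa'<\tfrac{3+\alpha}2,\qquad\kappa>\tfrac23\kappa'.$$
Assume that $0\in\Omega$, and let $\cO\supset\overline\Omega$ be an open ball of diameter $d$. By a \emph{phase} we mean one of the functions
$$\Psi=e\cdot x\quad(|e|=1),\qquad\text{or}\qquad\Psi=\pm\big((x_1-y_1)^2-(x_2-y_2)^2\big)\quad(n=2,\ y\in\Omega).$$
On $\cO$ we have $|\Psi|\leq A:=d+d^2$. All constants below are uniform in the phase.

Given a phase, choose Euclidean coordinates with origin in $\overline\cO$ in which either $\Psi=x_1+\mathrm{const}$ and $x_1\geq0$ on $\cO$, or $\Psi=x_1^2-x_2^2$. In these coordinates set
$$\varphi_B(x)=B\int_0^{x_1}\operatorname{arsinh}(Bz/10)\,dz .$$

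\subsection{A single time frequency}

\begin{lemma}\label{lem_static}
Let $\gamma$ be a real function on $\R^n$ with $C^\alpha$ norm (supremum norm if $\alpha=0$) at most $K$. There are $B_0$ and $C$, depending on $\gamma$ only through $K$, such that for $B\geq B_0$, $0\leq\tau\leq B^{\kappa'}$, $|\omega|\leq B^{\kappa'}$ and $\Phi=\tau\Psi+\varphi_B$,
$$B\sqrt{\tau+B}\,\|e^\Phi u\|_{L^2(\cO)}\leq C\|e^\Phi(i\omega\gamma-\Delta)u\|_{L^2(\cO)},\qquad u\in H^2_0(\cO).$$
\end{lemma}

\begin{proof}
We may assume $u\in C_c^\infty(\cO)$. Put $v=e^\Phi u$ and $\delta=\frac{3+\alpha}2-\kappa'$. Mollifying $\omega\gamma$ at scale $B^{-1/2}$ gives a real function $V$ with
\begin{equation}\label{moll}
|V-\omega\gamma|\leq CB^{3/2-\delta},\qquad|\nabla V|\leq CB^{2-\delta},\qquad|V|\leq CB^{\kappa'}.
\end{equation}
By the first bound, it suffices to prove the estimate with $V$ in place of $\omega\gamma$. Write
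$$\mathcal T=-e^\Phi\Delta e^{-\Phi}=\mathcal A+\mathcal S,\qquad\mathcal A=-\Delta-|\nabla\Phi|^2,\qquad\mathcal S=2\nabla\Phi\cdot\nabla+\Delta\Phi .$$
Expanding the square and integrating by parts, we get
\begin{equation}\label{square}
\|(\mathcal T+iV)v\|^2\geq\|\mathcal Av\|^2+J-2\|\nabla V\|_\infty\|\nabla v\|\,\|v\|,
\end{equation}
where
$$J=2\Re\langle\mathcal Av,\mathcal Sv\rangle=\int4\nabla^2\Phi(\nabla v,\nabla\bar v)+\big(4\nabla^2\Phi(\nabla\Phi,\nabla\Phi)-\Delta^2\Phi\big)|v|^2 .$$
We split $J=J_\varphi+J_\Psi$ according to $\nabla^2\Phi=\nabla^2\varphi_B+\tau\nabla^2\Psi$. Subscripts on $\Phi$ denote partial derivatives.

\emph{The term $J_\varphi$.} Write $\varphi=\varphi_B$ and $h=10/B$. With primes denoting $\p_1$,
$$\varphi''=B(x_1^2+h^2)^{-1/2},\qquad|\varphi'''|\leq h^{-1}\varphi'',\qquad|\varphi''''|\leq2h^{-2}\varphi''.$$
For both kinds of phase, $\Phi_{11}\geq\varphi''$, $|\Phi_1|\geq|\varphi'|$ and $|\Phi_1|\geq c\tau|x_1|$. Expanding $\int\varphi''|\p_1v+\Phi_1v|^2\geq0$ and integrating the cross term by parts gives
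$$\int\varphi''|\p_1v|^2\geq\int\varphi''(\varphi''-2\Phi_1^2-h^{-2})|v|^2 .$$
Consequently
\begin{align*}
J_\varphi&=\int4\varphi''(|\p_1v|^2+\Phi_1^2|v|^2)-\varphi''''|v|^2\\
&\geq\int\varphi''(\varphi''+2\Phi_1^2-3h^{-2})|v|^2\geq\int\varphi''\Big(\frac{B^2}{25}+\Phi_1^2\Big)|v|^2 .
\end{align*}
In the last step we used that $\varphi''\geq0.07B^2$ for $|x_1|\leq h$, that $|\varphi'|\geq B/2$ for $|x_1|\geq h$, and that $3h^{-2}=0.03B^2$.

\emph{The term $J_\Psi$.} It vanishes for a linear phase. For the quadratic phase, let $\p$ and $\bar\p$ be the complex derivatives, and put $P_1=\p-\p\Phi$ and $P_2=\bar\p-\bar\p\Phi$. Then $\mathcal T=-4P_2P_1$. Since $[P_2^*,P_2]=\varphi''/2\geq0$, we have $4\|P_2^*P_1v\|\leq\|\mathcal Tv\|$. Moreover,
$$4\Re\langle P_1v,P_2v\rangle=\int|\p_1v|^2-|\p_2v|^2+(\Phi_1^2-\Phi_2^2+4\tau+\varphi'')|v|^2 .$$
Therefore
\begin{align*}
J_\Psi&=8\tau\int|\p_1v|^2-|\p_2v|^2+(\Phi_1^2-\Phi_2^2)|v|^2\\
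&\geq-8\tau\|\mathcal Tv\|\,\|v\|-8\tau\int(4\tau+\varphi'')|v|^2 .
\end{align*}

\emph{Conclusion.} For large $B$ we have $8\tau\leq B^2/50$, because $\kappa'<2$. Also
$$\varphi''\Big(\frac{B^2}{50}+\Phi_1^2\Big)\geq cB\,\frac{B^2+\tau^2x_1^2}{|x_1|+B^{-1}}\geq c'B^2(\tau+B).$$
Thus $J\geq c'B^2(\tau+B)\|v\|^2-8\tau\|\mathcal Tv\|\,\|v\|-32\tau^2\|v\|^2$. By \eqref{moll},
$$8\tau\|\mathcal Tv\|\,\|v\|+32\tau^2\|v\|^2\leq\|(\mathcal T+iV)v\|^2+C\tau B^{\kappa'}\|v\|^2 .$$
Finally, the identity $\|\nabla v\|^2=\langle\mathcal Av,v\rangle+\||\nabla\Phi|v\|^2$ gives
$$\|\nabla v\|\leq B^{-1}\|\mathcal Av\|+C(\tau+B\log B)\|v\|.$$
So the last term in \eqref{square} is at most $\|\mathcal Av\|^2+o(B^2(\tau+B))\|v\|^2$ as $B\to\infty$. Inserting these bounds in \eqref{square} proves the lemma.
\end{proof}

\subsection{Summation over time frequencies}
Let $G^s_c(E)$ denote the compactly supported Gevrey functions from $\R$ to $E$. The Fourier transform in time of such a function satisfies
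\begin{equation}\label{decay}
\|\hat f(\omega)\|_E\leq Ce^{-2\mu|\omega|^{1/s}}\qquad\text{for some }\mu>0.
\end{equation}
We consider on $\R\times\cO$ operators
\begin{equation}\label{P}
P=\gamma\,\p_t-\Delta+p,\qquad p=p_0+\tau p_1,
\end{equation}
where $p_0,p_1\in G^s_c(L^\infty(\R^n))$, and $\gamma\in G_c^s(C^\alpha(\R^n))$ is real and of arbitrary sign. As before, $C^\alpha$ means $L^\infty$ if $\alpha=0$. The transpose $P^{\mathrm t}$ has the same form.

For $m\in\mathbb Z$ let $\omega_m=\operatorname{sgn}(m)|m|^\kappa$ and $I_m=[\omega_{m-1},\omega_{m+1}]$. Let $\psi_m$ be the piecewise linear function supported in $I_m$ with its peak $\psi_m(\omega_m)=1$. Then $\sum\psi_m=1$. Put $\Pi_m=\psi_m(-i\p_t)$ and
$$\beta_m=\tau^{1/\kappa}+|m|,\qquad B_m=\beta_m^{\kappa/\kappa'},\qquad\Phi_m=\tau\Psi+\varphi_{B_m}-D\beta_m .$$
On $\cO$ we have $0\leq\varphi_B\leq CB\log B$ and $|\p_B\varphi_B|\leq C\log B$. Since $\kappa<\kappa'$, we can fix $D$ so that, for all large $\tau$,
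\begin{equation}\label{weights}
-D\beta_m\leq\Phi_m-\tau\Psi\leq-\beta_m,\qquad|\Phi_m-\Phi_l|\leq2D|m-l|.
\end{equation}
Define
$$\|v\|_\tau^2=\sum_m\|e^{\Phi_m}\Pi_mv\|^2_{L^2(\R\times\cO)} .$$

\begin{proposition}\label{prop_carleman}
For all large $\tau$ and all $v\in H^1(\R;L^2(\cO))\cap L^2(\R;H^2_0(\cO))$, we have $\|v\|_\tau\leq\|Pv\|_\tau$.
\end{proposition}

\begin{proof}
We begin with a commutator bound. Let $b\in G^s_c(L^\infty)$, and let $\hat f$ be supported in $I_l$. We claim that, at almost every $x$,
\begin{equation}\label{comm}
\|[\Pi_m,b]f\|_{L^2(\R)}\leq C\langle l\rangle^{1-\kappa}e^{-(2D+1)|m-l|}\|f\|_{L^2(\R)}.
\end{equation}
On the Fourier side, the commutator has kernel $(2\pi)^{-1}(\psi_m(\omega)-\psi_m(\omega'))\hat b(\omega-\omega')$. If $|m-l|\leq2$, the Lipschitz constant of $\psi_m$ is at most $C\langle l\rangle^{1-\kappa}$, and \eqref{comm} follows from Young's inequality. If $|m-l|\geq3$, only $\omega\in I_m$ contributes, and then
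$$|\omega-\omega'|\geq c\max\big(|m-l|^\kappa,\langle l\rangle^{\kappa-1}\big).$$
By \eqref{decay}, the norm is at most $C\langle l\rangle^{1-\kappa}\exp(-c|m-l|^{\kappa/s})$. This implies \eqref{comm}, since $\kappa>s$.

Let $v_m=\Pi_mv$ and $Y_m=\|e^{\Phi_m}v_m\|$. We have
$$(i\omega_m\gamma-\Delta)v_m=\Pi_mPv-\gamma(\p_t-i\omega_m)v_m-pv_m-\sum_l\big([\Pi_m,\gamma]\p_tv_l+[\Pi_m,p]v_l\big).$$
Since $\tau$ and $|\omega_m|$ are at most $B_m^{\kappa'}$, we may apply Lemma~\ref{lem_static} for each $t$ and integrate. On $I_l$ we have $|\omega|\leq C\langle l\rangle^\kappa$ and $|\omega-\omega_l|\leq C\langle l\rangle$. Hence \eqref{weights} and \eqref{comm} give
$$B_m\sqrt{\tau+B_m}\,Y_m\leq C\|e^{\Phi_m}\Pi_mPv\|+C\sum_le^{-|m-l|}(\tau+\beta_l)Y_l .$$
By \eqref{weights}, all the sequences here are square summable. Since $\kappa'<2$ and $\kappa>\frac23\kappa'$, both $B_m\sqrt\tau/\tau$ and $B_m^{3/2}/\beta_m$ tend to infinity with $\tau$, uniformly in $m$. Taking $\ell^2$ norms, we can therefore absorb the last sum, and the proposition follows.
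\end{proof}

For $\mu>0$ put $\|F\|_{(\mu)}=\|e^{\mu|\omega|^{1/s}}\hat F\|_{L^2(\R\times\cO)}$.

\begin{corollary}\label{cor_solve}
Let $\Theta(x)$ be a smooth function whose real part is a phase, and let $\|F\|_{(\mu)}<\infty$. For large $\tau$, the equation $P(e^{\tau\Theta}U)=e^{\tau\Theta}F$ has a solution on $\R\times\cO$ with
$$\|U\|_{H^1(\R;L^2(\cO))}\leq C_\mu e^{D\tau^{1/\kappa}}\|F\|_{(\mu)} .$$
\end{corollary}

\begin{proof}
Let $v\in C_c^\infty(\R\times\cO)$. By \eqref{weights}, the inequality $\kappa>s$, and Proposition~\ref{prop_carleman} for $P^{\mathrm t}$,
$$\Big|\int e^{\tau\Theta}Fv\Big|\leq C\sum_me^{D\beta_m}\|\hat F\|_{L^2(I_{-m}\times\cO)}\|e^{\Phi_m}\Pi_mv\|\leq C_\mu e^{D\tau^{1/\kappa}}\|F\|_{(\mu)}\|P^{\mathrm t}v\|_\tau .$$
The Hahn--Banach theorem provides $r_m\in L^2(\R\times\cO)$ such that
$$\int e^{\tau\Theta}Fv=\sum_m\int r_m\,e^{\Phi_m}\Pi_mP^{\mathrm t}v,\qquad\Big(\sum_m\|r_m\|^2\Big)^{1/2}\leq C_\mu e^{D\tau^{1/\kappa}}\|F\|_{(\mu)}.$$
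Take $U=e^{-\tau\Theta}\sum_m\Pi_{-m}(e^{\Phi_m}r_m)$. By \eqref{weights}, its norm in $H^1(\R;L^2(\cO))$ is at most $C\sum\langle m\rangle^\kappa e^{-|m|}\|r_m\|$.
\end{proof}

\subsection{Localization in time and unique continuation}\label{sec_local}
Let $L=\gamma\p_t-\Delta+q$ be as in Theorem~\ref{thm_alt}, and let $I\subset(0,T)$ be a compact interval. Choose $\vartheta\in C_c^\infty((0,T))$ equal to one on a larger interval $I'\Supset I$. Choose a function $\theta$ of Gevrey order $s$ with
$$\theta\leq0,\qquad\theta=0\ \text{ on }I,\qquad\theta=-3A\ \text{ outside }I'.$$
Multiply $\gamma$ and $q$ by a Gevrey cutoff in $(0,T)$ that equals one on $\operatorname{supp}\vartheta$, and extend them in $x$ by bounded linear extension operators. We keep the notation $L$ for the result. Then $e^{\mp\tau\theta}Le^{\pm\tau\theta}=L\pm\tau\theta'\gamma$ has the form \eqref{P}.

\begin{proof}[Proof of Theorem~\ref{thm_alt}(i)]
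Take $L=L_1$. Extend $v$ by zero to $\cO$ and put $v_\tau=\vartheta e^{\tau\theta}v$. Since the Cauchy data vanish, $v_\tau\in L^2(\R;H^2_0(\cO))$, and
$$(L-\tau\theta'\gamma)v_\tau=\gamma\,\vartheta'e^{-3A\tau}v .$$
Proposition~\ref{prop_carleman}, with any phase, gives $\|v_\tau\|_\tau\leq Ce^{-2A\tau}$. For fixed $m$ it follows that $\|\Pi_mv_\tau\|\leq Ce^{-A\tau+D\beta_m}\to0$ as $\tau\to\infty$. But $v_\tau\to\mathbf 1_{\{\theta=0\}}v$ in $L^2$. Hence $v=0$ for $t\in I$, and $I$ is arbitrary.
\end{proof}

\section{Exponential solutions with harmonic phases}\label{sec_exp}

For $n\geq3$ we use
$$\Theta=\zeta\cdot x,\qquad\zeta\in\mathbb C^n,\quad\zeta\cdot\zeta=0,\quad|\Re\zeta|=1.$$
For $n=2$ we write $z=x_1+ix_2$ and $z_0=y_1+iy_2\in\Omega$, and we use
$$\Theta=(z-z_0)^2\qquad\text{or}\qquad\Theta=-(\bar z-\bar z_0)^2 .$$
In every case $e^{\tau\Theta}$ is harmonic and $\Re\Theta$ is a phase. For $n=2$, the product of the two exponentials is $E=e^{4i\tau(x_1-y_1)(x_2-y_2)}$.

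\subsection{Right inverses of the conjugated Laplacian}
The next lemma is essentially contained in \cite{SU,Bu,BIY}; the averaging over $z_0$ is taken from \cite{BIY}.

\begin{lemma}\label{lem_G}
For $\tau\geq2$ there is a linear operator $\cG$ on $L^2(\cO)$ such that $\Delta(e^{\tau\Theta}\cG f)=e^{\tau\Theta}f$ and $\|\cG\|\leq C_\eps\tau^{-1+\eps}$ for every $\eps>0$. If $n=2$, then also
\begin{equation}\label{average}
\int_\Omega\Big|\int_\cO E\,g\,\cG f\,dx\Big|\,dy\leq C\tau^{-2}\log\tau\,\|f\|\,\|g\|,\qquad f,g\in L^2(\cO).
\end{equation}
\end{lemma}

\begin{proof}
For $n\geq3$, \cite{SU} gives a right inverse of $\Delta+2\tau\zeta\cdot\nabla$ on $L^2(\cO)$ with norm at most $C/\tau$.

Let $n=2$ and $\Theta=(z-z_0)^2$; for the other choice, exchange $\p$ and $\bar\p$. Here $e^{-\tau\Theta}\Delta e^{\tau\Theta}=4\bar E\,\p\,E\,\bar\p$. We take
$$\cG f=\tfrac14\bar\p^{-1}(\bar Ew),\qquad w=\eta\,\p^{-1}(Ef),$$
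where $\p^{-1}$ and $\bar\p^{-1}$ are the Cauchy transforms and $\eta\in C_c^\infty(\R^2)$ equals one on $\cO$. Then $\|w\|_{H^1}\leq C\|f\|$. Let $\eta_\tau$ be a cutoff at scale $\tau^{-1/2}$ that equals one near $z_0$, and put $w_1=(1-\eta_\tau)w/(2\tau(\bar z-\bar z_0))$. Then
$$\bar\p^{-1}(\bar Ew)=\bar Ew_1+\bar\p^{-1}\big(\bar E(\eta_\tau w-\bar\p w_1)\big).$$
On bounded sets, $\bar\p^{-1}$ maps $L^p$ to $L^2$ for every $p>1$, and $H^1\subset L^r$ for every $r<\infty$. For $p$ close to $1$, H\"older's inequality bounds each of $\|w_1\|_{L^2}$, $\|\eta_\tau w\|_{L^p}$ and $\|\bar\p w_1\|_{L^p}$ by $C_\eps\tau^{-1+\eps}\|w\|_{H^1}$. This proves the norm estimate.

Next,
$$\Big|\int Eg\,\cG f\Big|=\frac14\Big|\int\eta\bar E\,\bar\p^{-1}(Eg)\,\p^{-1}(Ef)\Big|\leq C\|Eg\|_{H^{-1}}\|Ef\|_{H^{-1}} .$$
Up to a factor of modulus one, varying $y$ translates the Fourier transform of $Ef$ by $4\tau(y_2,y_1)$. Since $\int_\Omega\langle\xi+4\tau(y_2,y_1)\rangle^{-2}dy\leq C\tau^{-2}\log\tau$ uniformly in $\xi$, we obtain
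$$\int_\Omega\|Ef\|_{H^{-1}}^2\,dy\leq C\tau^{-2}\log\tau\,\|f\|^2.$$
The Cauchy--Schwarz inequality gives \eqref{average}.
\end{proof}

\subsection{Construction of the solutions}

\begin{proposition}\label{prop_cgo}
Let $L$ be as in Theorem~\ref{thm_alt}, and let $\chi\in G^s_c(\R)$ be supported in $(0,T)$. There is $f\in H^1(\R;L^2(\cO))$, independent of $\tau$ and $\Theta$, such that for large $\tau$ the equation $Lu=0$ has a solution $u\in H^{1,2}(M)$ with $u|_{t=0}=0$ and
$$u=e^{\tau\Theta}(\chi+\cG f+R),\qquad\|R\|_{H^1(0,T;L^2(\Omega))}\leq C\tau^{-3/2}.$$
The same holds for the equation $L^{\mathrm t}w=0$ with the condition $w|_{t=T}=0$.
\end{proposition}

\begin{proof}
The second statement follows from the first by reversing time. Localize as in Section~\ref{sec_local}, with $I\supset\operatorname{supp}\chi$. Put $Q=\gamma\p_t+q$, $f=Q\chi$ and $a_k=(\cG Q)^k\chi$. Each $a_k$ vanishes for $t\notin I$, and
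$$L\Big(e^{\tau\Theta}\sum_{k=0}^Ka_k\Big)=e^{\tau\Theta}Qa_K .$$
Let $\mu$ be such that \eqref{decay} holds for $\gamma$, $q$ and $\chi$. Since $|\omega|^{1/s}$ is subadditive,
$$\|Qg\|_{(\mu')}\leq C(\mu''-\mu')^{-s}\|g\|_{(\mu'')},\qquad0<\mu'<\mu''\leq\mu .$$
Dividing $[\mu/2,\mu]$ into $k$ equal parts, we get
\begin{equation}\label{ak}
\|a_k\|_{(\mu/2)}\leq C\big(C_\eps k^s\tau^{-1+\eps}\big)^k .
\end{equation}
Fix $s_1\in(s,\kappa)$ and let $K=\lfloor\tau^{1/s_1}\rfloor$. If $\eps$ is small and $\tau$ is large, the bracket in \eqref{ak} is at most $\tau^{-\eps}$ for all $k\leq K$. We use this for $k>2/\eps$, and \eqref{ak} itself for the remaining $k$. The result is
$$\sum_{k=2}^K\|a_k\|_{(\mu/2)}\leq C\tau^{-3/2},\qquad\|Qa_K\|_{(\mu/4)}\leq Ce^{-K}.$$
By Corollary~\ref{cor_solve} there is $U$ with $(L+\tau\theta'\gamma)(e^{\tau\Theta}U)=-e^{\tau\Theta}Qa_K$. Since $s_1<\kappa$, we have $\|U\|_{H^1(\R;L^2)}\leq Ce^{-K/2}$. As $\theta=0$ on $I$, the function
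$$u_0=e^{\tau\Theta}\Big(\sum_{k=0}^Ka_k+e^{\tau\theta}U\Big)$$
solves $Lu_0=0$ on $\R\times\cO$. By interior regularity for $\Delta$, $\vartheta u_0\in H^{1,2}(M)$.

On $M$, with the original coefficients, $L(\vartheta u_0)=\gamma\vartheta'e^{\tau\Theta-3A\tau}U$. This has $L^2$ norm $O(e^{-2A\tau})$. By \eqref{forward}, we obtain an exact solution $u$ by adding to $\vartheta u_0$ a function that vanishes at $t=0$ and is $O(e^{-2A\tau})$ in $H^{1,2}(M)$. Its contribution to $R$ is $O(e^{-A\tau})$.
\end{proof}

\section{Determination of $\gamma$ and $q$ from $\Gamma_{\gamma,q}$ via the Fourier transform}\label{sec_det}

\begin{lemma}\label{lem_identity}
Suppose that $\Gamma_{\gamma_1,q_1}=\Gamma_{\gamma_2,q_2}$. If $u,w\in H^{1,2}(M)$ satisfy $L_1u=0$, $u|_{t=0}=0$, $L_2^{\mathrm t}w=0$ and $w|_{t=T}=0$, then
\begin{equation}\label{identity}
\int_M\big((\gamma_1-\gamma_2)\,\p_tu+(q_1-q_2)\,u\big)\,w\,dt\,dx=0 .
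\end{equation}
\end{lemma}

\begin{proof}
Let $\tilde u$ solve $L_2\tilde u=0$ with the initial and boundary values of $u$. Then $\tilde u-u$ has zero Cauchy data on $\Sigma$, and $L_2(\tilde u-u)=(L_1-L_2)u$. Multiply by $w$ and integrate by parts.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_alt}(ii)]
Let $\chi_1,\chi_2\in G^s_c(\R)$ be supported in $(0,T)$, and set
$$G(x)=\int_0^T\big((\gamma_1-\gamma_2)\chi_1'+(q_1-q_2)\chi_1\big)\chi_2\,dt$$
in $\Omega$ and $G=0$ elsewhere. We claim that $G=0$. To see this, we insert in \eqref{identity} the solutions of Proposition~\ref{prop_cgo}, with leading amplitudes $\chi_1$ for $u$ and $\chi_2$ for $w$.

Let $n\geq3$. Given $\xi\in\R^n$, choose orthonormal vectors $e,e'$ orthogonal to $\xi$. For $u$ and $w$ take, respectively,
$$\zeta_\pm=\pm e+i\Big(-\frac{\xi}{2\tau}\pm\sqrt{1-\frac{|\xi|^2}{4\tau^2}}\;e'\Big).$$
The product of the exponentials is $e^{-i\xi\cdot x}$. Letting $\tau\to\infty$ gives $\hat G(\xi)=0$.

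Let $n=2$. Take $\Theta=(z-z_0)^2$ for $u$ and $\Theta=-(\bar z-\bar z_0)^2$ for $w$. Then \eqref{identity} consists of $\int EG\,dx$, of the terms linear in $\cG$, and of an error that is $O(\tau^{-3/2})$ uniformly in $y$. The terms linear in $\cG$ are time integrals of expressions $\int Eg\,\cG f\,dx$, with $f,g\in L^2(\R\times\cO)$ independent of $\tau$ and $y$. By \eqref{average},
$$\frac{2\tau}\pi\int EG\,dx\to0\qquad\text{in }L^1(\Omega,dy).$$
The left side is obtained from $G$ by the Fourier multiplier $e^{-i\xi_1\xi_2/(4\tau)}$, so it converges to $G$ in $L^2$. This proves the claim.

Choosing $\chi_1=1$ near $\operatorname{supp}\chi_2$ and varying $\chi_2$ gives $q_1=q_2$. Choosing $\chi_1=t$ near $\operatorname{supp}\chi_2$ then gives $\gamma_1=\gamma_2$.
\end{proof}

\section{Nonuniqueness via a solution with compact support}\label{sec_counter}

This section is independent of Sections~\ref{sec_energy}--\ref{sec_det}. We assume $s>\frac{3+\alpha}2$, and fix $s_0$ and $0<\eps<\frac14$ such that
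\begin{equation}\label{param}
\tfrac{3+\alpha}2+\eps<s_0<\min\big(2-\eps,(1-\eps)s\big).
\end{equation}
We first work on the half cylinder $r\geq0$, $y\in\T=\R/2\pi\mathbb Z$, with $\Delta=\p_r^2+\p_y^2$.

\begin{proposition}\label{prop_cyl}
There are real functions $c(t,r,y)\geq\frac12$, $q(r,y)$ and $v(t,r,y)\not\equiv0$ such that
\begin{equation}\label{cyl}
c\,\p_tv-\Delta v+qv=0\qquad\text{for }0\leq t\leq T,
\end{equation}
and:
\begin{itemize}
\item[(i)] $c\in G^s(C^\alpha)$, $v\in G^s(C^N)$ for all $N$, and $q\in C^\infty$;
\item[(ii)] for $r\leq1$, $c$ is constant, $q=0$ and $\p_rv=0$;
\item[(iii)] for $r\geq3$, $c=1$ and $q=v=0$.
\end{itemize}
Moreover, $\sup|q|$ can be made as small as we please.
\end{proposition}

A \emph{mode of type $(\lambda,k)$} is a function
$$Ce^{\lambda t-pr+iky},\qquad p=\sqrt{k^2+\lambda},\quad\Re p>0,$$
where $k\in\mathbb Z$ and $C\neq0$. It solves the heat equation, and its \emph{amplitude} at $r$ is $|Ce^{-pr}|$. We only use $\lambda=-1+i\omega$ with $0\leq\omega\leq C|k|^{s_0}$. By \eqref{param}, then, $p=|k|(1+O(|k|^{-\eps}))$.

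When applied to functions, the symbol $O(k^{-N})$ refers to each derivative, and $O(k^{-\infty})$ means $O(k^{-N})$ for every $N$.

\subsection{Raising the spatial frequency}

\begin{lemma}\label{lem_step}
Let $k$ be a large integer, and let $\lambda=-1+i\omega$ with $k^{s_0}/25\leq\omega\leq k^{s_0}$. Put $\ell=\lceil k^{1/2}\rceil$, $m=\lceil k^\eps\rceil$ and $k'=k+m\ell$, and let $I$ be an interval of length $14/\ell$. There are smooth functions $U$, $c$, $q$ on $I\times\T$, with $c$ and $q$ real, such that $\Delta U=(\lambda c+q)U$ and:
\begin{itemize}
\item[(i)] $c=1$ and $q=0$ near both ends of $I$;
\item[(ii)] near the left end, $e^{\lambda t}U$ is a mode of type $(\lambda,k)$, with amplitude $1$ at that end; near the right end, it is a mode of type $(\lambda,-k')$, with amplitude at most $1$ at that end;
\item[(iii)] $\|c-1\|_{C^\alpha}\leq Ck^{\frac{3+\alpha}2+\eps-s_0}$, $q=O(k^{-\infty})$, and $|\p^\beta U|\leq C_\beta e^{Ck^\eps}$ for every $\beta$.
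\end{itemize}
\end{lemma}

\begin{proof}
After a translation, $I=\{|X|\leq7\}$ in the variables $X=\ell r$, $Y=\ell y$. Let $p=\sqrt{k^2+\lambda}$ and $p'=\sqrt{k'^2+\lambda}$. For functions $g_\pm(X,Y)$ that are $2\pi$-periodic in $Y$, put
$$U_+=e^{-pr+iky+mg_+},\qquad U_-=e^{-p'r-ik'y+mg_-}.$$
With $\delta=2m\ell k/\omega$, differentiation gives
\begin{equation}\label{wkb}
\frac{\Delta U_\pm}{U_\pm}=\lambda\big(1-i\delta\,\mathcal N_\pm(g_\pm)\big),\qquad\mathcal N_\pm(g)=\mathcal D_\pm g+k^{-\eps}\mathcal M_\pm(g).
\end{equation}
Here $\mathcal D_\pm=-\p_X\pm i\p_Y$, and $\mathcal M_\pm(g)$ is a polynomial of degree two in the first and second derivatives of $g$. It has no constant term, and its coefficients are constants bounded uniformly in $k$. Indeed, the numbers $p/k-1$, $p'/k-1$, $k'/k-1$, $m\ell/k$ and $i\omega/\lambda-1$ are all $O(k^{-\eps})$. We want $\mathcal N_\pm(g_\pm)$ to be purely imaginary, and to agree where both $U_\pm$ are present.

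We use the following iteration twice. Let $\mathcal D$ be a linear operator between spaces of smooth functions, with a continuous linear right inverse $\mathcal D^{-1}$. Let $\mathcal M$ be a polynomial differential operator between the same spaces. Suppose that $e$ and the coefficients of $\mathcal M$ are $O(1)$. The iterates
$$h_0=\mathcal D^{-1}e,\qquad h_{j+1}=\mathcal D^{-1}\big(e-k^{-\eps}\mathcal M(h_j)\big)$$
satisfy $h_{j+1}-h_j=O(k^{-\eps(j+1)})$. Stopping after a number of steps that tends to infinity slowly enough with $k$, we obtain $h$ with
\begin{equation}\label{iter}
\mathcal Dh+k^{-\eps}\mathcal M(h)=e+O(k^{-\infty}),\qquad h=\mathcal D^{-1}e+O(k^{-\eps}).
\end{equation}

\emph{Step 1: two approximate solutions on a curved band.} Let $\xi=X-4\cos Y$, and consider the band $|\xi|\leq2$, which lies in $|X|\leq6$. Choose a smooth real $\zeta(X)$ with $\zeta=1$ for $X\leq-1$ and $\zeta=0$ for $X\geq1$. For $|Y|\leq\pi$ set
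$$g^0_+=2\cos Y-X+i\big(Y-\pi\operatorname{sgn}(Y)\,\zeta(X)\big),\qquad g^0_-=-\overline{g^0_+}.$$
On the band, $\zeta=0$ near $Y=0$ and $\zeta=1$ near $Y=\pm\pi$. So $g^0_\pm$ are smooth and periodic there. We have $\Re\mathcal D_+g^0_+=1-1=0$. Hence $\mathcal D_+g^0_+=\mathcal D_-g^0_-=ib_0$ for a real function $b_0$.

The operators $\mathcal D_\pm$ have continuous right inverses on the smooth functions on the band: extend to the cylinder by a linear extension operator, and convolve with a fundamental solution. By \eqref{iter} there are $g_\pm=g^0_\pm+O(k^{-\eps})$ on the band with
$$\mathcal N_\pm(g_\pm)=ib_0+O(k^{-\infty}).$$
Since $(p'-p)r=mX(1+O(k^{-\eps}))$, we have, in the variables $(X,Y)$,
\begin{equation}\label{H}
H:=m^{-1}\log|U_-/U_+|=-X-2\Re g^0_++O(k^{-\eps})=\xi+O(k^{-\eps}).
\end{equation}
Thus $U_+$ dominates on the left side of the band and $U_-$ on the right side, although $k'>k$.

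\emph{Step 2: connection to pure modes.} We modify $g_+$ for $\xi<-1$ and extend it to $\xi\leq2$, so that it is $O(1)$, it is constant for $\xi\leq-2$, and
$$\Re\mathcal N_+(g_+)=O(k^{-\infty}).$$
First multiply $g_+$ by a cutoff in $\xi$ that equals $1$ for $\xi\geq-\frac32$ and $0$ for $\xi\leq-2$. Call the result $\hat g$. Up to an error $O(k^{-\infty})$, $\Re\mathcal N_+(\hat g)$ is supported in $-2\leq\xi\leq-1$.

We look for a correction $h=h_1+ih_2$ that vanishes for $\xi\geq-1$ and is constant for $\xi\leq-2$. In the coordinates $(\xi,Y)$,
$$-\Re\mathcal D_+h=\p_\xi(h_1+4h_2\sin Y)+\p_Yh_2 .$$
Let $e$ be real and supported in $-2\leq\xi\leq-1$, with mean $\langle e\rangle(\xi)$ over $Y$. The right side equals $e$ if $h_2$ is the primitive of $e-\langle e\rangle$ in $Y$ with mean zero, and
$$h_1=-4h_2\sin Y+\int_{-1}^\xi\langle e\rangle .$$
This $h$ is of the required form, so $\Re\mathcal D_+$ has a continuous right inverse between these two spaces. Apply \eqref{iter} with $\mathcal M(h)=\Re(\mathcal M_+(\hat g+h)-\mathcal M_+(\hat g))$, and replace $g_+$ by $\hat g+h$.

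In the same way, we modify $g_-$ for $\xi>1$ and make it constant for $\xi\geq2$. Now glue $\Im\mathcal N_+(g_+)$ to $\Im\mathcal N_-(g_-)$ by a partition of unity in $|\xi|\leq1$. This gives a real function $b$, supported in $|\xi|\leq2$ and $O(1)$ in the variables $(X,Y)$, such that
$$\mathcal N_\pm(g_\pm)=ib+O(k^{-\infty})\qquad\text{on }\{\pm\xi\leq1\}.$$

\emph{Step 3: gluing.} Let $\eta=1$ on $(-\infty,\frac12]$ and $\eta=0$ on $[1,\infty)$, with $0\leq\eta\leq1$. Put
$$c^0=1+\delta b,\qquad U^0=\eta(\xi)U_++\eta(-\xi)U_-,\qquad\mathcal E=(\Delta-\lambda c^0)U^0 .$$
Let $U_*$ be the dominant function, namely $U_+$ to the left of the curve $H=0$ and $U_-$ to its right. By \eqref{H}, where a cutoff varies, the function it multiplies is at most $e^{-m/3}|U_*|$. Together with \eqref{wkb}, this gives $\mathcal E/U_*=O(k^{-\infty})$ on each side of the curve.

The zeros of $U^0$ lie on the curve $H=0$, so we remove the error near it. On the strip $|H|<k^{-2}$, solve
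$$U_+^{-1}(\Delta-\lambda c^0)(U_+w)=-\mathcal E/U_+$$
with $w=0$ on the boundary. The operator on the left is $\Delta$ plus a first order part with coefficients bounded by $Ck$, and the strip has width at most $Ck^{-2}$. By Poincar\'e's inequality the problem is coercive. Elliptic estimates, rescaled to the width of the strip, lose only powers of $k$. Hence $w=O(k^{-\infty})$. Put
$$U=U^0+\eta(k^2|H|)\,U_+w .$$
Then $(\Delta-\lambda c^0)U$ vanishes for $|H|\leq k^{-2}/2$. Elsewhere $|U|\geq C^{-1}k^{-2}|U_*|$. Consequently $V=(\Delta-\lambda c^0)U/U$ defines a smooth function that is $O(k^{-\infty})$ and is supported in $|\xi|\leq2$. Write $V=\lambda c^1+q$ with $c^1$ and $q$ real, and let $c=c^0+c^1$.

The equation and (i) hold by construction. We have $\|c-1\|_{C^\alpha}\leq C\delta\ell^\alpha$, which is the bound in (iii). The factors $e^{mg_\pm}$ lie between $e^{-Cm}$ and $e^{Cm}$ in modulus. The factors $e^{-pr}$ and $e^{-p'r}$ decrease in modulus across $I$ by at least $e^{-\sqrt k}$, and their ratio is at most $e^{Cm}$. Since $m=o(\sqrt k)$, the remaining assertions follow after $U$ is multiplied by a constant.
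\end{proof}

\subsection{Changing the time frequency}

\begin{lemma}\label{lem_time}
Let $k$ be a large integer, $N=k^{1-\eps}/4$, and let $I$ be an interval of length $k^{-\eps}$. Let $\lambda_j=-1+i\omega_j$ with $0\leq\omega_j\leq4k^{s_0}$ for $j=1,2$. Let $Z_1$ be a mode of type $(\lambda_1,k_1)$, $4k\leq|k_1|\leq5k$, with amplitude $1$ at the left end of $I$. There are a mode $Z_2$ of type $(\lambda_2,2k)$, and real smooth functions $v$, $c$ on $\R\times I\times\T$, such that $c\,\p_tv=\Delta v$ and:
\begin{itemize}
\item[(i)] $c=1$ near both ends of $I$, $v=\Re Z_1$ near the left end, and $v=\Re Z_2$ near the right end, at which $Z_2$ has amplitude at most $e^{-10N}$;
\item[(ii)] $c$ and $v$ extend holomorphically to $|\Im t|\leq N/(80k^{s_0})$, and there
$$|\p^\beta(c-1)|\leq C_\beta e^{-N/2},\qquad|\p^\beta(e^tv)|\leq C_\beta e^{N/2}.$$
\end{itemize}
\end{lemma}

\begin{proof}
Normalize $Z_2$ so that the two amplitudes agree at the midpoint of $I$. The decay rate of $Z_1$ is at least $3.9k$, and that of $Z_2$ lies between $1.9k$ and $2.1k$. So the amplitude bound in (i) holds. Moreover, on each outer quarter of $I$ one amplitude is at most $e^{-N}$ times the other. Let
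$$v^0=\eta_1(r)\Re Z_1+\eta_2(r)\Re Z_2,$$
where $\eta_2$ rises from $0$ to $1$ inside the first quarter and $\eta_1$ falls from $1$ to $0$ inside the last. The error $\mathcal E=(\p_t-\Delta)v^0$ is supported inside these two quarters. We correct it on each of them separately.

Let $Z$ be the dominant mode on the quarter in question, of type $(\lambda,l)$, with $p=p_1+ip_2$ and amplitude $A(r)$. Write $\lambda Z=f_0+if_1$ with $f_0,f_1$ real, and put
$$g=(p_2^2+l^2-p_1^2)f_0+2p_1p_2f_1 .$$
Since $\nabla f_0=(-p_1f_0+p_2f_1,\,-lf_1)$, we have
\begin{equation}\label{D0}
W_0:=\nabla f_0\cdot\nabla f_0+f_0g=(p_2^2+l^2)\,|\lambda|^2A^2e^{-2t}.
\end{equation}
Now define
$$f=\p_tv^0,\qquad W=\nabla f\cdot\nabla f+fg,\qquad\theta=\frac{\mathcal E}{2W},\qquad v=v^0+\theta f^2 .$$
With $\mathcal R=f(\p_t-\Delta)\theta+2\theta(\p_t-\Delta)f-4\nabla\theta\cdot\nabla f$, one computes
\begin{align*}
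(\p_t-\Delta)v&=\mathcal E-2\theta\,\nabla f\cdot\nabla f+f\mathcal R=f\,(2\theta g+\mathcal R),\\
\p_tv&=f\,(1+f\p_t\theta+2\theta\p_tf).
\end{align*}
Both expressions contain the factor $f$. Therefore $c\,\p_tv=\Delta v$ holds with
\begin{equation}\label{c}
c=1-\frac{2\theta g+\mathcal R}{1+f\p_t\theta+2\theta\p_tf},
\end{equation}
provided that the denominators do not vanish. Off the support of $\mathcal E$ we have $c=1$ and $v=v^0$.

It remains to estimate these functions. The functions $f_0,f_1,f,g,\mathcal E$ extend to entire functions of $t$, and \eqref{D0} persists. In the strip in (ii), $|e^{\pm i\omega_jt}|\leq e^{N/20}$. Say that $u$ has \emph{order} $(a,b)$ if, in this strip,
$$|\p^\beta u|\leq C_\beta k^{C_\beta}e^{aN}\big(Ae^{-\Re t}\big)^b\qquad\text{for all }\beta.$$
Then $f_0$, $f$ and $g$ have order $(\frac1{20},1)$, while $\mathcal E$ and $f-f_0$ have order $(-\frac{19}{20},1)$. So $W-W_0$ has order $(-\frac9{10},2)$. By \eqref{D0}, $W$ has no zeros, $1/W$ has order $(0,-2)$, and $\theta$ has order $(-\frac{19}{20},-1)$. It follows that $2\theta g+\mathcal R$ and $f\p_t\theta+2\theta\p_tf$ have order $(-\frac9{10},0)$, and that $\theta f^2$ has order $(-\frac{17}{20},1)$. Both amplitudes are at most $1$ on $I$, and powers of $k$ are $e^{o(N)}$. This justifies \eqref{c} and proves (ii).
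\end{proof}

\subsection{The solution on the cylinder}

\begin{proof}[Proof of Proposition~\ref{prop_cyl}]
Let $k_j=2^j$ and $N_j=k_j^{1-\eps}/4$ for $j\geq J$, where $J$ is large. Let $\lambda_J=-1$, and $\lambda_j=-1+ik_j^{s_0}$ for $j>J$.

For $r\leq2$, put $k=4k_J$ and $p=\sqrt{k^2-1}$. Choose a smooth nondecreasing $\eta(r)$ with $\eta=0$ for $r\leq1$ and $\eta=1$ for $r\geq\frac32$. Define
$$v=e^{-t}\cos(ky)\exp\Big(-p\int_0^r\eta\Big),\qquad c=k^2-\eta^2p^2+\eta'p\geq1,\qquad q=0 .$$
Then \eqref{cyl} and (ii) hold. Near $r=2$, we have $c=1$, and $v$ is the real part of a mode of type $(\lambda_J,4k_J)$ with amplitude at most $1$.

We continue by stages. At the start of stage $j$, $v$ is the real part of a mode of type $(\lambda_j,k)$ with $4k_j\leq|k|\leq5k_j$. Let $A_j$ be its amplitude. First, Lemma~\ref{lem_time} converts it into a mode of type $(\lambda_{j+1},k_{j+1})$. Next we apply Lemma~\ref{lem_step} repeatedly with $\lambda=\lambda_{j+1}$, until the spatial frequency first reaches $4k_{j+1}$ in modulus. At each step we reflect $y$ if necessary, multiply $U$ by the constant that matches the incoming mode, and put $v=\Re(e^{\lambda t}U)$.

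Each step raises the frequency by at least $k_{j+1}^{1/2+\eps}$ and by at most $k_{j+1}$, and it has length at most $14k_{j+1}^{-1/2}$. So the final frequency is at most $5k_{j+1}$, and stage $j$ has length at most $Ck_j^{-\eps}$. For large $J$ the stages accumulate at some $r_\infty<3$. We set $c=1$ and $q=v=0$ for $r\geq r_\infty$.

We check the regularity. The function $q$ is $O(k_j^{-\infty})$ on stage $j$. Hence it is smooth, and it is uniformly small when $J$ is large. For $r\geq2$ write $c=1+c'+c''$, where $c'$ comes from Lemma~\ref{lem_step} and $c''$ from Lemma~\ref{lem_time}. The function $c'$ is independent of time. It is a sum of terms with disjoint supports whose $C^\alpha$ norms tend to zero by \eqref{param}. So $c'\in C^\alpha$. Also, $c\geq\frac12$ for large $J$.

We have $A_{j+1}\leq e^{-10N_j}A_j$ and $N_{j+1}\leq2N_j$, so $A_j\leq e^{-5N_j}$ for $j>J$. By the two lemmas, on stage $j>J$ both $u=c''$ and $u=e^tv$ are holomorphic for $|\Im t|\leq N_j/(80k_j^{s_0})$, and they satisfy $|\p^\beta u|\leq C_\beta e^{-N_j/2}$ there. By \eqref{param}, $k_j^{s_0}\leq(4N_j)^s$. Cauchy's estimates therefore give, for real $t$,
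$$|\p_t^h\p_{r,y}^\beta u|\leq C_\beta\,h!\,(CN_j^{s-1})^he^{-N_j/2}\leq C_\beta\,C_1^h\,(h!)^s\,e^{-N_j/4},\qquad h\geq0,$$
where $C_1$ is independent of $j$ and $h$. On the remaining part of $r<r_\infty$ the functions are smooth, and analytic in time. Thus $c''$ and $v$ vanish to infinite order at $r_\infty$ and belong to $G^s(C^N)$ for every $N$. In particular, \eqref{cyl} also holds at $r=r_\infty$.
\end{proof}

\subsection{Transfer to $\R^n$}

\begin{proof}[Proof of Theorems~\ref{thm_counter} and \ref{thm_uc}(ii)]
Write $x=(\varrho\cos y,\varrho\sin y,x'')$ with $x''\in\R^{n-2}$. For $\varrho>0$ define $r\geq0$ by
$$\cosh r=\frac{1+|x|^2}{2\varrho}.$$
This is the distance from $(1,0)$ in the hyperbolic half space $\{(\varrho,x''):\varrho>0\}$. In these toroidal coordinates the Euclidean metric is
$$\varrho^2\big(dr^2+\sinh^2r\,g_{\mathbb S^{n-2}}+dy^2\big),$$
where the middle term is absent for $n=2$. The set $\{r\leq4\}$ is a compact solid torus, or an annulus if $n=2$. After a translation and a dilation, which only multiplies heat capacities by a constant, we may assume that it lies in $\mathcal B$.

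Let $S(r)>0$ be smooth, constant near $r=0$, and equal to $\sinh r$ for $r\geq1$. Let $\sigma_0$ be a smooth positive function on $\overline\Omega$ that equals $(\varrho S(r))^{2-n}$ on $\{r\leq4\}$. If $u=u(r,y)$ is independent of $r$ for $r\leq1$, then on this torus
$$\nabla\cdot(\sigma_0\nabla u)=\sigma_0\varrho^{-2}(\p_r^2u+\p_y^2u).$$
Take $c,q,v$ from Proposition~\ref{prop_cyl}, and put $\rho_0=\sigma_0\varrho^{-2}c$ and $q_0=\sigma_0\varrho^{-2}q$ on the torus. Extend $v$ and $q_0$ by zero, and extend $\rho_0$ smoothly as a positive function that is independent of time off the torus. By Proposition~\ref{prop_cyl}(ii), these functions are smooth near $r=0$. The function $v$ solves
\begin{equation}\label{base}
\rho_0\,\p_th-\nabla\cdot(\sigma_0\nabla h)+q_0h=0\qquad\text{in }M.
\end{equation}

Since $\sigma_0$ is fixed and $\sup|q_0|$ can be made small, the problem
$$\nabla\cdot(\sigma_0\nabla h_1)=q_0h_1\ \text{ in }\Omega,\qquad h_1|_{\p\Omega}=1$$
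has a smooth positive solution. It is a time-independent solution of \eqref{base}. For small $\delta>0$, $h_2=h_1+\delta v$ is a second positive solution. Define
$$\rho_j=h_j^2\rho_0,\qquad\sigma_j=h_j^2\sigma_0,\qquad j=1,2 .$$
These pairs satisfy Hypothesis~\ref{hypo}. They differ in both components and agree outside $[0,T]\times\mathcal B$. Both $\sigma_j$ are smooth, and $\sigma_1$ is independent of time.

Because $h_j$ solves \eqref{base}, for every $u\in H^{1,2}(M)$ we have
$$\big(\rho_j\p_t-\nabla\cdot\sigma_j\nabla\big)(u/h_j)=h_j\big(\rho_0\,\p_tu-\nabla\cdot(\sigma_0\nabla u)+q_0u\big).$$
Hence multiplication by $h_1/h_2$ maps solutions of \eqref{heat} for the first pair to solutions for the second. It preserves the zero initial condition. It also preserves the temperature and the flux on $\Sigma$, since $h_1=h_2$ and $\sigma_1=\sigma_2$ near $\Sigma$. Therefore $\Lambda_{\rho_1,\sigma_1}=\Lambda_{\rho_2,\sigma_2}$.

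Finally, $v/h_1$ is a nonzero smooth solution of $\rho_1\p_tu=\nabla\cdot(\sigma_1\nabla u)$ that vanishes near $\Sigma$. This proves Theorem~\ref{thm_uc}(ii).
\end{proof}

\end{document}
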